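\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Hidden scaling symmetry and anomalous exponents\\ in an energy-conserving cascade}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hidden symmetry conjecture asserts that an intermittent cascade becomes self-similar once velocities and time are measured in units set by the instantaneous amplitude at the scale of observation. We prove it for a nonlinear, energy-conserving shell model with viscosity. This is the forced dyadic model in which every coupling coefficient fluctuates randomly, with a small amplitude $\eps$, on the turnover time of its own shell. The normalized stationary measures converge when first the Reynolds number and then the shell number tend to infinity, and the limit is scale invariant. Structure functions of all orders $|p|\le c/\eps$ obey asymptotic power laws. Their exponents $\zeta_p$ are given by Perron--Frobenius eigenvalues of an operator built from the ideal equations. The exponents are anomalous: $\zeta_p$ is strictly concave, $\zeta_3=1$, and Kolmogorov's lognormal formula of 1962 holds to leading order in $\eps$. The dissipation has a nonzero inviscid limit, which is a singular measure in time of dimension $2\zeta_3'/(1-\zeta_3')<1$. No closure or scaling hypothesis is used.
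\end{abstract}

\section{Introduction}

In a turbulent cascade, the moments of velocity fluctuations are powers of the scale, but the exponents are not proportional to the order of the moment. This phenomenon, intermittency, rules out self-similarity in the ordinary sense~\cite{Frisch}. Kolmogorov suggested in 1962 that ratios of fluctuations at different scales, now called multipliers, might be self-similar nevertheless, and he proposed a lognormal law for the intermittent fluctuations~\cite{K62}; see~\cite{BBP,ECC} for shell models. Parisi and Frisch described the same phenomenon as a superposition of many local scaling laws~\cite{PF}.

Mailybaev~\cite{M} traced these ideas to a single symmetry. Divide the velocities by their instantaneous amplitude at a reference scale, and measure time in instantaneous turnover times at that scale. The ideal equations then do not depend on the reference scale. The conjecture of~\cite[\S3.3]{M} is that the stationary statistics inherit this \emph{hidden symmetry}: the normalized measure has a limit when first the Reynolds number and then the reference wavenumber tend to infinity. Under this conjecture and further spectral assumptions, the exponents are expressed through Perron--Frobenius eigenvalues~\cite[\S4.3]{M}. Simulations of the Sabra model and of the Navier--Stokes equations support the conjecture~\cite{M21,M22,MT22}.

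A proof is available for the solvable model of~\cite{Msolv}. That model does not conserve energy, has no viscosity, and is designed so that small scales do not act on larger ones. Perturbative calculations of exponents in stochastic cascades go back to Eggers~\cite{Eggers}. The closest work to ours is~\cite{M26}, which follows the study of a linear model in~\cite{MT26}. It adds weak, scale-invariant white noise to the energy transfer of the dyadic model and obtains the exponents by a formal expansion, assuming hidden symmetry. The rigorous results of~\cite{CFP,CF,FGV} on the dyadic model with deterministic or random forcing concern the Kolmogorov state and anomalous dissipation.

Here we prove the conjecture and its predicted consequences for a variant of the model of~\cite{M26} in which the fluctuations are bounded and correlated in time. To our knowledge, this is the first proof of hidden symmetry in a nonlinear cascade that conserves energy.

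\subsection{The shell model and its symmetries}

Let $k_n=2^n$. For $n\ge0$ we consider
\begin{align}
\frac{du_n}{dt}&=a_{n-1}k_{n-1}u_{n-1}^2-a_nk_nu_nu_{n+1}-\Rey^{-1}k_n^{2\alpha}u_n+f_n,\qquad a_n=1+\eps b_n, \label{model}\\
db_n&=-\kappa\,\omega_nb_n\,dt+\sqrt{\omega_n}\,G(b_n)\,d\beta_n,\qquad \omega_n=2^{-1/3}k_nu_n. \label{noise}
\end{align}
The first term in \eqref{model} is absent for $n=0$. The force is $f_0=2^{1/3}$ and $f_n=0$ for $n>0$; any other constant $f_0>0$ reduces to this one by rescaling. We fix $\alpha\ge1$, the value $\alpha=1$ being ordinary viscosity. For $\eps=0$, equation \eqref{model} is the dyadic model~\cite{DN,KP}.

In \eqref{noise}, $\omega_n$ is the inverse turnover time of shell $n$, and the $\beta_n$ are independent Brownian motions. We assume that $G$ is Lipschitz on $[-1,1]$ and that
\begin{equation}\label{G}
G(\pm1)=0,\qquad G(0)\ne0,\qquad \Lip(G)^2<2\kappa .
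\end{equation}
An example is $\kappa=1$, $G(b)=(1-b^2)/2$. The variables $b_n$ stay in $[-1,1]$.

A \emph{stationary state} is a stationary weak solution of \eqref{model}--\eqref{noise}, defined for $t\in\mathbb R$, with $u_n\ge0$, $|b_n|\le1$, and $\sum u_n^2$ bounded by a constant that may depend on $\Rey$.

The nonlinearity conserves energy for every realization of the coefficients. The \emph{ideal} equations, which have $n\in\mathbb Z$ and no force or viscosity, are invariant in law under the temporal and spatial scalings
\[
(u_n,b_n)(t)\mapsto(u_n/a,\,b_n)(t/a),\qquad (u_n,b_n)\mapsto(k_mu_{n+m},\,b_{n+m}).
\]
These are the symmetries on which~\cite{M} is based. The fluctuations thus introduce no scale of length or time.

\subsection{Hidden symmetry and intermittency}

We prove the following for every sufficiently small $\eps>0$.
\begin{itemize}
\item The stationary states have a unique limit as $\Rey\to\infty$ (Theorem~\ref{T1}).
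\item The double limit of normalized measures exists and has the hidden symmetry. It is characterized by the ideal equations (Theorem~\ref{T2}).
\item For $|p|\le c/\eps$, the structure functions satisfy $S_p(k_n)\sim C_pk_n^{-\zeta_p}$, with $\zeta_p$ given by a Perron--Frobenius eigenvalue. The hidden-symmetric measure determines these exponents (Theorem~\ref{T3}).
\item The function $\zeta_p$ is strictly concave, $\zeta_3=1$, and
\[
\zeta_p=\frac p3-\frac{\chi}{18}\,p(p-3)+O\big(\eps^3(|p|+|p|^3)\big),\qquad \chi\sim\chi_0\eps^2,\quad \chi_0>0 .
\]
All ordinary scaling symmetries are broken (Theorem~\ref{T4} and Corollary~\ref{C2}).
\item The dissipation converges to a nonzero singular measure in time, whose dimension is expressed through $\zeta_3'$ (Theorem~\ref{T5}).
\end{itemize}

Although $\eps$ is small, the stationary state is not close to the Kolmogorov solution at small scales. Fluctuations accumulate along the cascade, so $k_n^{1/3}u_n$ is neither bounded nor bounded away from zero. The clocks of two nearby solutions therefore drift apart at small scales. The main observation is that the normalization of~\cite{M} removes this obstacle. In normalized variables, evolving for a while and then moving one shell toward small scales is a contraction. The evolution erases differences in the fast shells, and the shift pushes differences in the slow shells away.

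\subsection{Structure of the paper}

Section~\ref{S2} constructs the normalized dynamics and proves the basic comparison estimate. Section~\ref{S3} treats the inviscid limit. Section~\ref{S4} establishes the hidden symmetry and the power laws, and Section~\ref{S5} shows that these laws are anomalous. Proofs are collected at the end of each section.

Throughout, $0<\eps\le\eps_0$ with $\eps_0=\eps_0(\kappa,G)$ sufficiently small. Positive constants $c$, $C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $\kappa$ and $G$ unless stated otherwise. In particular, they do not depend on $\eps$. Constants in estimates for viscous solutions may also depend on $\alpha$.

\section{Normalized system}\label{S2}

\subsection{Multipliers and normalized time}

Put $\gamma=2^{2/3}$ and $w_n=2^{-1/3}k_n^{1/3}u_n$, so that the Kolmogorov solution is $w_n\equiv1$. Add dummy shells $w_n=1$, $b_n=0$ for $n<0$. Then $\omega_n=\gamma^nw_n$, and \eqref{model} becomes
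\begin{equation}\label{w}
\dot w_n=\gamma^n\big(a_{n-1}w_{n-1}^2-a_nw_nw_{n+1}-d_nw_n\big),\qquad d_n=\Rey^{-1}k_n^{2\alpha}\gamma^{-n},\quad n\ge0 .
\end{equation}
A positive solution is described by the state
\[
x=(\xi_j,b_j)_{j\in\mathbb Z},\qquad \xi_j=\eps^{-1}\log(w_j/w_{j-1}).
\]
The spatial scaling acts as the shift $(gx)_j=x_{j+1}$. Without viscosity,
\[
\frac{d\log w_n}{dt}=\eps\,\omega_nF_n,\qquad F_n(x)=\eps^{-1}\big(a_{n-1}e^{-2\eps\xi_n}-a_ne^{\eps\xi_{n+1}}\big).
\]
Fix a reference shell $m$ and introduce the time $d\tau=\omega_m\,dt$. For the ideal equations, the shifted state $g^mx$ obeys the \emph{normalized system}
\begin{equation}\label{norm}
d\xi_j=(\Omega_jF_j-\Omega_{j-1}F_{j-1})\,d\tau,\qquad
db_j=-\kappa\,\Omega_jb_j\,d\tau+\sqrt{\Omega_j}\,G(b_j)\,d\beta_j ,
\end{equation}
where $\Omega_0=1$ and $\Omega_j=\gamma e^{\eps\xi_j}\Omega_{j-1}$. The new $\beta_j$ are the time-changed integrals $\int\sqrt{\omega_m}\,d\beta_{m+j}$, which are again independent Brownian motions. System \eqref{norm} does not depend on $m$.

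We need two modifications of \eqref{norm}. In the system \emph{forced at $j_0$}, the coordinates with $j<j_0$ are set to zero and $F_{j_0-1}$ is replaced by zero. For inviscid solutions of \eqref{w}, the state $g^mx$ solves the system forced at $-m$. The system \emph{truncated to $[j_0,j_1]$} is forced at $j_0$, and its coordinates with $j>j_1$ are also set to zero.

The drift of $\xi_j$ is $\Omega_{j-1}B_j$, where
\begin{equation}\label{B}
B_j=\gamma e^{\eps\xi_j}F_j-F_{j-1}=\ell_j(\xi)+s_j(b)+r_j,
\end{equation}
\[
\ell_j(\xi)=2\xi_{j-1}-(2\gamma-1)\xi_j-\gamma\xi_{j+1},\qquad s_j(b)=\gamma(b_{j-1}-b_j)-(b_{j-2}-b_{j-1}).
\]
The remainder $r_j$ depends on the same six variables. On the box $|\xi_i|\le M$, $|b_i|\le1$, its $C^1$ norm is at most $C(M)\eps$. In a system forced at $j_0$, the expansion of $B_{j_0}$ has the same form with the additional term $-\xi_{j_0}$.

\subsection{Invariant set and comparison of solutions}

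Define the weights $W_j=2^{j/3}$ for $j\le0$ and $W_j=2^{-j}$ for $j\ge0$. Let
\[
\X=\Big\{x:\ |b_m|\le1\ \text{ and }\ \sum_jW_{j-m}\,\xi_j^2\le M^2\ \text{ for all } m\in\mathbb Z\Big\}.
\]
This set is shift invariant and compact in the product topology, and $|\xi_j|\le M$ on it.

\begin{proposition}\label{P1}
There is an absolute constant $M$ such that the $\xi$-equations of every truncated system leave $\X$ positively invariant. This holds for arbitrary continuous functions $b_j(\tau)\in[-1,1]$, $j_0\le j\le j_1$.
\end{proposition}

We fix this $M$. For two states $x,x'\in\X$, let $\Delta$ denote the difference and a bar the arithmetic mean of corresponding quantities. Put
\[
V=\sum_jW_j\big[(\Delta\xi_j)^2+\Gamma(\Delta b_j)^2\big],\qquad
\mathcal D=\sum_jW_j\bar\Omega_{j-1}\big[(\Delta\xi_j)^2+(\Delta b_j)^2\big].
\]

\begin{proposition}\label{P2}
There is a constant $\Gamma\ge1$ with the following property. Let $x(\tau)$ and $x'(\tau)$ be solutions in $\X$, driven by the same Brownian motions, each of the full, a forced, or a truncated system. Let $I$ be the set of indices at which both satisfy \eqref{norm}. If both are forced at the same $j_0$, add all $j\le j_0$ to $I$. Then
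\begin{equation}\label{comp}
\E\Big[V(\tau)+c\int_0^\tau\mathcal D\,ds\ \Big|\ \mathcal F_0\Big]\le V(0)+C\tau\sum_{j\notin I}0.8^{|j|},
\end{equation}
where $\mathcal F_0$ is the $\sigma$-algebra at the initial time.
\end{proposition}

\begin{corollary}\label{C1}
For each $x\in\X$, system \eqref{norm} has a pathwise unique solution $x(\tau)\in\X$ with $x(0)=x$.
\end{corollary}

We equip $\X$ with the metric $\sqrt V$, which induces the product topology. Neither $\X$ nor this metric depends on $\eps$.

\subsection{Proofs of Propositions~\ref{P1}, \ref{P2} and Corollary~\ref{C1}}

Once $M$ is chosen, we take $\eps$ so small that $|r_j|\le1$ and $e^{\eps M}\le1.005$.

\begin{lemma}\label{L1}
Let $\Omega_0=1$ and $\gamma e^{-\eps M}\le\Omega_j/\Omega_{j-1}\le\gamma e^{\eps M}$. Put $D_j=W_j\Omega_{j-1}$ and $|v|_D^2=\sum D_jv_j^2$. Then $D_{j+1}\asymp D_j$ and $D_j\le0.8^{|j|}$. For every bounded sequence $v$,
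\begin{equation}\label{coer}
\sum_jD_jv_j\ell_j(v)\le-\frac13|v|_D^2,\qquad
\sum_jD_j\Big(\sum_{i\in\langle0,j\rangle}|v_i|\Big)^2\le C|v|_D^2,
\end{equation}
where $\langle0,j\rangle$ is the set of integers between $0$ and $j$, endpoints included.
\end{lemma}

\begin{proof}
Up to a factor $e^{\pm\eps M}$, the ratio $q_j=D_{j+1}/D_j$ equals $2$ for $j<0$ and $\gamma/2$ for $j\ge0$. Hence $D_j\le0.8^{|j-i|}D_i$ for $i\in\langle0,j\rangle$, and $D_0\le1$. Next,
\[
\sum_jD_jv_j\ell_j(v)=-(2\gamma-1)|v|_D^2+\sum_j\frac{2q_j-\gamma}{\sqrt{q_j}}\,\big(\sqrt{D_j}\,v_j\big)\big(\sqrt{D_{j+1}}\,v_{j+1}\big).
\]
Here $|2q_j-\gamma|/\sqrt{q_j}\le1.8$ and $2\gamma-1>2.17$, which gives the first inequality. For the second, bound the square of the inner sum by $C\sum_{i\in\langle0,j\rangle}0.9^{-|j-i|}v_i^2$ and sum first over $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
Let $V_m=\sum_jW_{j-m}\xi_j^2$. For $m\notin[j_0,j_1]$, the sum $V_m$ is at most its value at the nearest endpoint. So there are only finitely many constraints. It suffices to show that $V_m$ strictly decreases whenever $x\in\X$ and $V_m=M^2$. Shifting the indices multiplies all the $\Omega_j$ by a common positive factor, so we may take $m=0$.

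We have $|s_j|+|r_j|\le7$, and the additional term $-\xi_{j_0}$ has a favourable sign. By Lemma~\ref{L1},
\[
\frac12\frac{dV_0}{d\tau}\le-\frac13|\xi|_D^2+7\sum_jD_j|\xi_j|\le-\frac16|\xi|_D^2+C_0
\]
with an absolute constant $C_0$. Fix $J$ with $\sum_{j<-J}W_j\le1/2$. Since $|\xi_j|\le M$ and $V_0=M^2$, we have $\sum_{j\ge-J}W_j\xi_j^2\ge M^2/2$. Also $\Omega_{j-1}\ge2^{-J-1}$ for $j\ge-J$. Thus $|\xi|_D^2\ge2^{-J-2}M^2$, and any $M$ with $M^2>6\cdot2^{J+2}C_0$ will do.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
We apply Lemma~\ref{L1} to the sequence $\bar\Omega_j$. The logarithmic mean is at most the arithmetic mean, so
\[
|\Delta\Omega_j|\le\bar\Omega_j|\Delta\log\Omega_j|,\qquad
|\Delta\sqrt{\Omega_j}|\le\sqrt{\bar\Omega_j}\,|\Delta\log\Omega_j| .
\]
Both $|\Delta\log\Omega_j|$ and $|\Delta\log\Omega_{j-1}|$ are at most $\eps\sum_{i\in\langle0,j\rangle}|\Delta\xi_i|$.

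Suppose first that $I=\mathbb Z$. Write $\Delta(\Omega_{j-1}B_j)=\bar\Omega_{j-1}\Delta B_j+\bar B_j\Delta\Omega_{j-1}$. By \eqref{B} and \eqref{coer}, the derivative of $\sum W_j(\Delta\xi_j)^2$ is at most
\[
-\frac23|\Delta\xi|_D^2+C|\Delta\xi|_D|\Delta b|_D+C\eps\big(|\Delta\xi|_D^2+|\Delta b|_D^2\big)\le-\frac12|\Delta\xi|_D^2+C_1|\Delta b|_D^2 .
\]
Common forcing at $j_0$ only adds the negative term $-2D_{j_0}(\Delta\xi_{j_0})^2$.

Split the products in the $b$-equation in the same way. By \eqref{G} and Young's inequality, the It\^o drift of $(\Delta b_j)^2$ satisfies
\[
-2\kappa\,\Delta b_j\,\Delta(\Omega_jb_j)+\big[\Delta\big(\sqrt{\Omega_j}\,G(b_j)\big)\big]^2
\le\bar\Omega_j\big[-c'(\Delta b_j)^2+C(\Delta\log\Omega_j)^2\big]
\]
for some $c'>0$. By \eqref{coer}, the drift of $\sum W_j(\Delta b_j)^2$ is therefore at most $-c'|\Delta b|_D^2+C\eps^2|\Delta\xi|_D^2$. Choose $\Gamma\ge1$ with $c'\Gamma\ge C_1+1$, and then $\eps_0$ small. The drift of $V$ is then at most $-\mathcal D/4$.

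For $j\notin I$, both the actual contribution to the drift and the expression used above are $O(D_j)$. This gives the last term in \eqref{comp}. All the series converge uniformly because $D_j\le0.8^{|j|}$. The same bound shows that the martingale part of $V$ has bounded quadratic variation on finite intervals. Taking expectations completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Setting coordinates to zero preserves $\X$. Solve the system truncated to $[-N,N]$ from the truncated initial state. Its coefficients are Lipschitz. The $b_j$ stay in $[-1,1]$ by \eqref{G}, and the solution stays in $\X$ by Proposition~\ref{P1}. By \eqref{comp}, these solutions form a Cauchy sequence in mean square. Each equation of \eqref{norm} involves finitely many coordinates, so the limit is a continuous solution. Uniqueness is \eqref{comp} with $I=\mathbb Z$.
\end{proof}

\section{Inviscid limit}\label{S3}

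\subsection{The stationary state at infinite Reynolds number}

In the dissipation range the multipliers are far from their Kolmogorov values, and viscous solutions do not lie in $\X$. Moreover, each shell acts back on the previous one. The next theorem shows that the dissipation range nevertheless leaves no trace in the limit.

\begin{theorem}\label{T1}
Stationary states exist for every $\Rey\ge1$, and they have $w_n>0$ for all $n$. As $\Rey\to\infty$, any family of them converges in law to the same stationary solution $x(t)$ of the inviscid equations, which takes values in $\X$. For each $n$ and all sufficiently large $\Rey$, the variable $w_n$ lies almost surely between two positive constants independent of $\Rey$.
\end{theorem}

Convergence refers to the product of the spaces of continuous paths of the coordinates. The limit does not depend on $\alpha$.

\subsection{Proof of Theorem~\ref{T1}}

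Let $\mathcal E=\frac12\sum_{n\ge0}\gamma^{-n}w_n^2$ and $\Pi_n=a_nw_n^2w_{n+1}$, so that $\Pi_{-1}=w_0$. Up to the factor $\gamma$, these are the energy and the energy flux. From \eqref{w},
\begin{equation}\label{bal}
\frac{d}{dt}\,\frac{\gamma^{-n}w_n^2}{2}=\Pi_{n-1}-\Pi_n-d_nw_n^2 .
\end{equation}

\begin{lemma}\label{L2}
Let $w\ge0$ solve \eqref{w} for $t\in\mathbb R$, with $\sup_t\mathcal E<\infty$ and $\frac12\le a_n(t)\le\frac32$. Then $\mathcal E(t)\le C$ and $\int_t^{t+1}w_n^2\,ds\le C$ for all $t$ and $n$, with $C$ independent of $\Rey$.
\end{lemma}

\begin{proof}
All integrals below are over time intervals of unit length. Summing \eqref{bal} over the shells up to $n$ gives
\begin{equation}\label{fl}
\int(\Pi_n+d_nw_n^2)\le\sup_t\mathcal E+\int w_0 .
\end{equation}
Let $Z$ be the maximum of $1$ and the supremum of $\int w_n^2$ over all $n$ and all unit intervals. It is finite by \eqref{fl}, since $d_n\to\infty$.

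For $s<t$, the value $\mathcal E(t)$ exceeds $\mathcal E(s)$ by at most the integral of $w_0$ over $[s,t]$. Averaging over $s\in[t-1,t]$ gives $\sup\mathcal E\le CZ$. So the right side of \eqref{fl} is at most $C_1Z$.

If $d_n\ge2C_1$, then $\int w_n^2\le Z/2$. Otherwise $d_{n+1}\le C$, and we integrate the equation for $w_{n+1}$:
\[
\frac12\int w_n^2\le\gamma^{-n-1}\sup_tw_{n+1}+C\Big(\int\Pi_{n+1}\Big)^{1/2}\Big(\int w_{n+2}\Big)^{1/2}+C\int w_{n+1}\le CZ^{3/4}.
\]
Hence $Z\le\max(1,Z/2,CZ^{3/4})$, and $Z\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{Existence.} Set $u_n=0$ for $n>N$. The resulting finite system has continuous coefficients and leaves invariant the compact set $u_n\ge0$, $\sum u_n^2\le4\Rey^2$, $|b_n|\le1$. It thus has global weak solutions. Take a limit point of the time averages of their path laws, and then a limit point as $N\to\infty$. The drift and diffusion coefficient of each coordinate are bounded continuous functions of finitely many coordinates. So the laws are tight and the martingale problem passes to the limit~\cite{EK}. This gives a stationary state. In any stationary state, variation of constants in \eqref{w} gives $w_n>0$ by induction on $n$.

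\emph{Regularity of limits.} Fix a path of a stationary state and an integer $N$. Let $\widetilde w$ solve the inviscid equations \eqref{w} for $0\le n\le N$ with the same functions $a_n(t)$. We impose $\widetilde w_{N+1}=\widetilde w_N$, and $\widetilde w_n=1$ at time $-N$. Up to a change of time, this is the system truncated to $[0,N]$. By Proposition~\ref{P1} its state stays in $\X$, so $|\log\widetilde w_n|\le\eps M(n+1)$.

Put $e_n=w_n-\widetilde w_n$ and
\[
\mathcal H=\frac12\sum_{n=0}^N2^{-n}\gamma^{-n}e_n^2 .
\]
The weight $2^{-n}$ is the device used for uniqueness by Barbato, Flandoli and Morandin~\cite{BFM}. We use the identity
\[
2(w_nw_{n+1}-\widetilde w_n\widetilde w_{n+1})=e_n(w_{n+1}+\widetilde w_{n+1})+e_{n+1}(w_n+\widetilde w_n).
\]
The terms containing $e_ne_{n+1}$ cancel, and
\[
\dot{\mathcal H}=-\sum_{n<N}2^{-n-1}a_n(w_{n+1}+\widetilde w_{n+1})e_n^2-2^{-N}a_Ne_N(w_Nw_{N+1}-\widetilde w_N^2)-\sum_{n\le N}2^{-n}d_nw_ne_n .
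\]

We estimate the three terms. First, $\widetilde w_{n+1}\ge c\gamma^{-n}$, and $\gamma^{-N}e_N^2\le C$ by Lemma~\ref{L2}. So the first term is at most $-c\mathcal H+C2^{-N}$. Next, $-w_ne_n\le\widetilde w_n^2/4$, and $w_n\le C2^{n/3}$ by Lemma~\ref{L2}. So the second term is at most
\[
C2^{-N}\widetilde w_N^2(w_{N+1}+w_N)\le C2^{-N/2},
\]
and the third is at most $C_N/\Rey$. Since $\mathcal H(-N)\le C$, we obtain
\[
\mathcal H(0)\le Ce^{-cN}+C2^{-N/2}+C_N/\Rey .
\]

Choose first $N$ and then $\Rey$ large. For fixed $n$, the vector $(w_0,\dots,w_n)$ at time zero is then uniformly close to the corresponding vector of a state in $\X$. This proves the last assertion of the theorem.

By Lemma~\ref{L2}, the coefficients of each equation are bounded uniformly in $\Rey\ge1$. The path laws are therefore tight. Every limit point is a stationary inviscid solution, and by the estimate just proved it takes values in $\X$.

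\emph{Uniqueness of the limit.} Take the dummy shell $m=-1$ as the reference shell, so that $\tau=t/\gamma$. Every limit point then solves the system forced at $j_0=1$. Compare it with the system truncated to $[1,N]$, started from zero and driven by the same Brownian motions. Here $\mathcal D\ge V/\Gamma$, because $\Omega_{j-1}\ge1$ for $j\ge1$. By \eqref{comp},
\[
\frac1\tau\int_0^\tau\E V\,ds\le\frac C\tau+C\,0.8^N .
\]
The law of the truncated solution does not depend on the limit point. Letting $\tau,N\to\infty$ shows that all limit points have the same one-time law. Comparison with truncated solutions started from the truncated initial state then shows that they have the same path law.
\end{proof}

\section{Hidden scaling symmetry}\label{S4}

\subsection{The transfer operator}

Let $x(\tau)$ be the solution of \eqref{norm} with $x(0)=x$. Put
\[
Y(\tau)=\eps\int_0^\tau F_0(x(s))\,ds,
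\]
which is the increment of the logarithm of the reference amplitude. For $p\in\mathbb C$, define
\begin{equation}\label{K}
K_p\varphi(x)=\frac1T\int_0^T\E\Big[e^{(p-1)Y(\tau)+p\eps\xi_1(\tau)}\,\varphi\big(gx(\tau)\big)\Big]\,d\tau .
\end{equation}
This operator acts on Lipschitz functions on $\X$, with the norm $\|\varphi\|=\sup|\varphi|+\Lip(\varphi)$. It involves neither the force nor the viscosity.

\begin{proposition}\label{P3}
There are constants $T$ and $c_1$ such that, for complex $|p|\le c_1/\eps$,
\[
K_p^n\varphi=R_p^n\,\nu_p(\varphi)H_p+O(0.92^n\|\varphi\|)
\]
in norm. Here $R_p$ is a simple eigenvalue with $|R_p-1|\le0.01$. The eigenfunction $H_p$ and the eigenfunctional $\nu_p$ satisfy $\nu_p(1)=\nu_p(H_p)=1$ and $\|H_p-1\|\le1/2$. All three are analytic in $p$, and $\|\nu_p-\nu_1\|\le C\eps(1+|p|)$. For real $p$, the number $R_p$ and the function $H_p$ are positive, and $\nu_p$ is a probability measure.
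\end{proposition}

We decrease $c_1$ so that $e^{c_1M}\le1.01$, and we put $\rho=0.95$.

\subsection{Hidden symmetry and structure functions}

For a stationary state, real $p$ and large $\Rey$, define the probability measure
\[
\nu_p^{\Rey,m}(\varphi)=\frac{\E\big[u_m^p\,\varphi(g^mx)\big]}{\E\,u_m^p}.
\]
The state $g^mx$ records the normalized velocities $u_{m+j}/u_m$ and the coefficients $b_{m+j}$. The weight $u_m$ is the one produced by the change of time $d\tau=\omega_m\,dt$. Thus $\nu_1^{\Rey,m}$ is the scaled normalized measure $g_\star^m\nu^{\Rey}$ of~\cite[\S3.3]{M}, for the amplitude $A=u_0$. In our variables the hidden scaling acts by
\[
g_\star\nu(\varphi)=\frac{\nu(e^{\eps\xi_1}\varphi\circ g)}{\nu(e^{\eps\xi_1})}.
\]

\begin{theorem}\label{T2}
For any family of stationary states, the double limit
\[
\nu^\infty=\lim_{m\to\infty}\ \lim_{\Rey\to\infty}\nu_1^{\Rey,m}
\]
exists weakly in the product topology, and $g_\star\nu^\infty=\nu^\infty$. The measure $\nu^\infty$ equals $\nu_1$. It is the only invariant probability measure of the normalized system \eqref{norm} in $\X$.
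\end{theorem}

The shell model analysis of~\cite{M} uses the amplitude $A=(\sum_{n<0}k_n^2u_n^2)^{1/2}$. It differs from ours by the factor $(\sum_{j<0}\Omega_j^2)^{1/2}$, which is positive and continuous on $\X$. So the double limit exists for that choice as well.

\begin{theorem}\label{T3}
For real $|p|\le c_1/\eps$, there is $C_p>0$ such that
\begin{equation}\label{Sp}
S_p(k_n):=\lim_{\Rey\to\infty}\E\,u_n^p=C_p\,k_n^{-\zeta_p}\big(1+O(\rho^n)\big),\qquad \zeta_p=\frac p3-\log_2R_p .
\end{equation}
The measures $\lim_{\Rey\to\infty}\nu_p^{\Rey,m}$ converge to $\nu_p$, with error $O(\rho^m\|\varphi\|)$ on Lipschitz functions, and
\begin{equation}\label{eig}
\nu_p\big(e^{p\eps\xi_1}\varphi\circ g\big)=R_p\,\nu_p(\varphi).
\end{equation}
The measure $\nu^\infty$ determines the exponents through
\begin{equation}\label{det}
\int(u_n/u_0)^p\,d\nu^\infty\asymp k_n^{-\zeta_p},\qquad n\ge1 .
\end{equation}
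\end{theorem}

Equation \eqref{eig} is the counterpart of the eigenvalue problem in~\cite[\S4.3]{M}. The operator there is defined through conditional densities of the multipliers and is assumed to have a dominant eigenvalue. The operator \eqref{K} needs no such densities.

\subsection{Proofs of Proposition~\ref{P3} and Theorems~\ref{T2} and~\ref{T3}}

\begin{proof}[Proof of Proposition~\ref{P3}]
We perturb a contracting Markov operator, as in the spectral method for limit theorems~\cite{HH}. Let $K$ be the operator \eqref{K} without the exponential factor.

The ratio $W_{j-1}/W_j$ equals $2^{-1/3}$ for $j\le0$. For $j\ge1$ it equals $2$, and there $\bar\Omega_{j-1}\ge1$. Hence
\[
V(gx,gx')\le2^{-1/3}V(x,x')+2\Gamma\,\mathcal D(x,x').
\]
By \eqref{comp} with $I=\mathbb Z$,
\[
\frac1T\int_0^T\E\,V\big(gx(\tau),gx'(\tau)\big)\,d\tau\le\Big(2^{-1/3}+\frac CT\Big)V(x,x').
\]
Fix $T$ so that the bracket is at most $0.81$. Then $\Lip(K\varphi)\le0.9\,\Lip(\varphi)$. Since $K$ is Markov and $\X$ is bounded, $K^n$ converges in norm to a rank-one projection onto the constants, with error $O(0.9^n)$. The resolvent of $K$ is thus bounded, uniformly in $\eps$, on the set $|z|\ge0.92$, $|z-1|\ge0.01$.

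Let $U$ be the exponent in \eqref{K}, and suppose $\eps(1+|p|)\le1$. Then $|U|\le C\eps(1+|p|)$. For two initial states, \eqref{comp} gives $\E|\Delta U|\le C\eps(1+|p|)\sqrt{V(x,x')}$. Consequently
\[
\|K_p-K\|\le C\eps(1+|p|).
\]
Also, $K_p$ is analytic in $p$. For small $c_1$ and $\eps_0$, the Neumann series bounds the resolvent of $K_p$ on the same set. Integration over the circles $|z-1|=0.01$ and $|z|=0.92$ gives an analytic rank-one spectral projection $\mathcal P_p$, within $C\eps(1+|p|)$ of that of $K$, and the stated remainder~\cite{Kato}. We put $H_p=\mathcal P_p1$ and $\mathcal P_p\varphi=\nu_p(\varphi)H_p$.

For real $p$, the operator $K_p$ is real and positive. So $R_p$ and $H_p$ are real, and they are positive because they are close to $1$. Finally, $R_p^{-n}K_p^n\to\mathcal P_p$ shows that $\nu_p$ is positive.
\end{proof}

From now on, expectations refer to the inviscid stationary state of Theorem~\ref{T1}, unless stated otherwise. We use the following standard fact; see~\cite{CFS} or~\cite[Proposition~1]{M}. If a measurable flow preserves a probability measure $\mu$, and $\omega$ is bounded above and below by positive constants, then the flow with the new time $d\tau=\omega\,dt$ preserves $\omega\,d\mu$. We apply it to time translations on path space.

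Fix $l\ge0$. Let $\Psi$ be one of $\xi_l$, $b_l$, or $w_l^q$ with real $|q|\le2/\eps$. Put $\Psi^*=1$ in the first two cases and $\Psi^*=\Psi$ in the third. For $m\ge l$ and complex $|p|\le c_1/\eps$, define
\[
\Lambda_m(\varphi)=\E\big[\Psi\,w_m^p\,\varphi(g^mx)\big],\qquad N_m=\E\big[\Psi^*\,|w_m^p|\big].
\]

\begin{lemma}\label{L3}
We have
\begin{equation}\label{rec}
|\Lambda_{m+1}(\varphi)-\Lambda_m(K_p\varphi)|\le C\,0.9^{m-l}N_m\|\varphi\| .
\end{equation}
There is a number $c(p)$, depending on $\Psi$ and analytically on $p$, such that
\begin{equation}\label{asym}
\Lambda_m(\varphi)=R_p^{m-l}\Big(c(p)\,\nu_p(\varphi)+O\big(\rho^{m-l}N_l\|\varphi\|\big)\Big).
\end{equation}
If $p$ is real and $\Psi=w_l^q$, then $c(p)\asymp N_l$ and $N_m\asymp R_p^{m-l}N_l$.
\end{lemma}

\begin{proof}
Write
\[
\Lambda_{m+1}(\varphi)=\E\Big[w_m\cdot\Psi\,w_m^{p-1}e^{p\eps\xi_{m+1}}\varphi(g^{m+1}x)\Big].
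\]
Define the stopping time $t(\tau)$ by $\int_0^{t(\tau)}\omega_m\,dt=\tau$. By the invariance just recalled, we may evaluate everything after the first factor $w_m$ at time $t(\tau)$, and then average over $0\le\tau\le T$.

The process $\widetilde x(\tau)=g^mx(t(\tau))$ solves the system forced at $-m$, and
\[
w_m(t(\tau))=w_m(0)\exp\Big(\eps\int_0^\tau F_0(\widetilde x)\,ds\Big).
\]
We make two replacements. First, replace $\widetilde x$ by the solution of the full system \eqref{norm} with the same initial state and the same Brownian motions, adding independent ones for $j<-m$. By \eqref{comp}, the conditional mean square distance is $O(0.8^m)$ for $\tau\le T$. The exponential weight is bounded and Lipschitz, so the error is $O(0.9^mN_m\|\varphi\|)$.

Second, replace $\Psi(t(\tau))$ by $\Psi(0)$. Shell $l$ evolves at the rate $\Omega_{l-m}\le0.64^{m-l}$. So the increments of $\xi_l$ and $q\log w_l$ are $O(0.64^{m-l})$, and the conditional mean of the absolute increment of $b_l$ is $O(0.8^{m-l})$. The error is $O(0.8^{m-l}N_m\|\varphi\|)$.

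After these replacements, conditioning on time zero gives exactly $\Lambda_m(K_p\varphi)$. This proves \eqref{rec}.

Let $\theta_m=\Lambda_{m+1}-\Lambda_mK_p$. Since $N_{m+1}\le1.01N_m$, we have $\|\theta_m\|\le C\,0.91^{m-l}N_l$. Insert Proposition~\ref{P3} into
\[
\Lambda_m=\Lambda_lK_p^{m-l}+\sum_{i=l}^{m-1}\theta_iK_p^{m-1-i}.
\]
This gives \eqref{asym} with $c(p)=\Lambda_l(H_p)+\sum_{i\ge l}R_p^{l-1-i}\theta_i(H_p)$. The series converges uniformly in $p$.

In the last case, $\Lambda_m$ is a positive measure of mass $N_m$, so $\Lambda_m(H_p)\asymp N_m$. The ratio $\Lambda_{m+1}(H_p)/(R_p\Lambda_m(H_p))$ lies between two positive constants. By \eqref{rec} it equals $1+O(0.9^{m-l})$. The partial products of these ratios therefore lie between two positive constants, which gives both remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Theorem~\ref{T1}, including its bounds on $w_m$, the limit $\Rey\to\infty$ replaces viscous expectations by inviscid ones. Lemma~\ref{L3} with $l=0$ and $\Psi=1$ gives
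\begin{equation}\label{main}
\E\big[w_m^p\,\varphi(g^mx)\big]=R_p^m\big(c(p)\,\nu_p(\varphi)+O(\rho^m\|\varphi\|)\big),
\end{equation}
with $c(p)\asymp1$ for real $p$. This proves \eqref{Sp} and the convergence to $\nu_p$. Relation \eqref{eig} follows from the identity $\Lambda_{m+1}(\varphi)=\Lambda_m(e^{p\eps\xi_1}\varphi\circ g)$.

Now take $\Psi=w_l^{1-p}$, so that $N_l=\E\,w_l$. The lemma gives
\[
\E\big[w_l\,(w_{l+n}/w_l)^p\big]\asymp R_p^n\,\E\,w_l
\]
uniformly in $l$ and $n$. Dividing by $\E\,w_l$ and letting $l\to\infty$ proves \eqref{det} for the measure $\nu_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The convergence and the symmetry are the case $p=1$ of Theorem~\ref{T3}.

To prove invariance, fix $\tau$ and put $\varphi_\tau(x)=\E\,\varphi(x(\tau))$, where $x(\tau)$ solves \eqref{norm}. This function is Lipschitz by \eqref{comp}. Repeat the change of time and the first replacement in the proof of Lemma~\ref{L3}, with $p=1$, $\Psi=1$ and without the shift. We obtain
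\[
|\Lambda_m(\varphi)-\Lambda_m(\varphi_\tau)|\le C_\tau\,0.9^mN_m\|\varphi\| .
\]
Dividing by $N_m$ and letting $m\to\infty$ gives $\nu_1(\varphi_\tau)=\nu_1(\varphi)$.

If $\nu'$ is also invariant, drive solutions with initial laws $\nu_1$ and $\nu'$ by the same Brownian motions. For a Lipschitz function $\varphi$ of finitely many coordinates, \eqref{comp} gives
\[
|\nu_1(\varphi)-\nu'(\varphi)|^2\le\frac{C_\varphi}{\tau}\,\E\int_0^\tau\mathcal D\,ds\le\frac{C'_\varphi}{\tau}.
\]
Letting $\tau\to\infty$ shows that $\nu'=\nu_1$.
\end{proof}

\section{Intermittency}\label{S5}

\subsection{Anomalous exponents}

Theorem~\ref{T3} does not yet exclude a linear function $\zeta_p$. We now show that arbitrarily weak fluctuations destroy Kolmogorov scaling.

By \eqref{G}, two solutions of $db=-\kappa b\,d\tau+G(b)\,d\beta$ with the same noise approach each other in mean square. This equation thus has a unique invariant law. Its mean is zero, and its variance $v$ is positive because $G(0)\ne0$. Let $\mathbf e$ be the sequence with $\mathbf e_0=1$ and all other entries zero. Consider the linear system
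\begin{gather}
\kappa Q_j=\gamma^{j-1}\big[\ell_j(Q)+v\,s_j(\mathbf e)\big], \label{Q}\\
\gamma^i\big[\ell_i(P_{\cdot j})+s_i(Q_{j-\cdot})\big]+\gamma^j\big[\ell_j(P_{i\cdot})+s_j(Q_{i-\cdot})\big]=0, \label{P}
\end{gather}
for $i,j\in\mathbb Z$, where the dot marks the index on which $\ell$ or $s$ acts.

\begin{theorem}\label{T4}
There is $c_2>0$ such that, on the interval $|p|\le c_2/\eps$, the function $\zeta_p$ is analytic and
\[
\zeta_0=0,\qquad \zeta_3=1,\qquad c\eps^2\le-\zeta_p''\le C\eps^2 .
\]
With $\chi=-9\zeta_0''$, we have
\begin{equation}\label{K62}
\zeta_p=\frac p3-\frac\chi{18}\,p(p-3)+O\big(\eps^3(|p|+|p|^3)\big).
\end{equation}
System \eqref{Q}--\eqref{P} has a unique bounded solution, and
\[
\lim_{\eps\to0}\frac{\chi}{\eps^2}=\chi_0:=\frac9{\log2}\sum_jP_{0j}>0 .
\]
\end{theorem}

Formula \eqref{K62} is the law of Kolmogorov's 1962 theory~\cite{K62,Frisch}. A correction of the same form was found formally for white noise in~\cite{M26}.

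\begin{corollary}\label{C2}
In the inviscid stationary state, $(\log_2u_n+n\zeta_0')/\sqrt n$ converges in law to a centred normal variable of variance $\chi/(9\log2)$. In particular, there is no $h$ for which $k_n^hu_n$ has a limiting law on $(0,\infty)$.

If $|p|<c_2/\eps$, $h=\zeta_p'$ and $\eta>0$, then
\[
\limsup_{n\to\infty}\Big|\frac1n\log_2\mathbb P\big(k_n^{-h-\eta}\le u_n\le k_n^{-h+\eta}\big)+\zeta_p-ph\Big|\le|p|\eta .
\]
\end{corollary}

The first statement says that all ordinary scaling symmetries are broken. The second is the probabilistic form of the Parisi--Frisch formalism~\cite{PF,Frisch}: the local exponent $h$ occurs with codimension $\zeta_p-ph$.

\subsection{Fractal dissipation}

\begin{theorem}\label{T5}
As $\Rey\to\infty$, the dissipation $\Rey^{-1}\sum_nk_n^{2\alpha}u_n^2\,dt$ converges in law, as a random measure on the time axis. Its mean rate converges to $f_0\,\E\,u_0>0$. Almost surely, the limiting measure charges every interval, and at almost every time with respect to this measure its local dimension is
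\[
\frac{2\zeta_3'}{1-\zeta_3'}=1-\frac34\chi+O(\eps^3)<1 .
\]
In particular, it is singular with respect to Lebesgue measure.
\end{theorem}

\subsection{Proofs of Theorems~\ref{T4}, \ref{T5} and Corollary~\ref{C2}}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $\lambda(p)=\log R_p$, so that $\zeta_p=p/3-\lambda(p)/\log2$. Taking $p=0$ and $\varphi=1$ in \eqref{eig} gives $\lambda(0)=0$. The same relation shows that $\nu_0$ is shift invariant. By stationarity and \eqref{bal}, $\E\,\Pi_n=\E\,w_0$ for all $n$. Since $\Pi_n\asymp w_n^3$ on $\X$, we get $\lambda(3)=0$.

The function $\lambda$ is analytic and bounded by $0.02$ in the disc $|p|<c_1/\eps$. By Cauchy's estimates, $|\lambda''|\le C\eps^2$ and $|\lambda'''|\le C\eps^3$ in the disc of half the radius. Taylor's formula and $\lambda(3)=0$ give \eqref{K62}. It remains to prove that $\lambda''(0)/\eps^2$ has the stated positive limit. The lower bound on $-\zeta_p''$ then follows from the bound on $\lambda'''$, provided $c_2$ is small.

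\emph{Step 1: the variance.} By \eqref{main}, for complex $p$ near zero and large $n$,
\[
\log\E\,w_n^p=n\lambda(p)+O(1),
\]
because $c(0)=1$. Differentiating twice gives $\mathrm{Var}(\log w_n)/n\to\lambda''(0)$.

Apply \eqref{asym} with $p=0$ and $\Psi=\xi_l$ or $b_l$. The choice $\varphi=1$ shows that $c(0)=\E\Psi$ in this case. Together with \eqref{main}, this gives
\[
|\Cov(\Psi,\varphi(g^mx))|\le C\rho^{m-l}\|\varphi\| .
\]
So the covariances of the variables $\xi_j$ and $b_j$ decay exponentially in the distance between the indices, uniformly in $\eps$. The same bound passes to $\nu_0$. Since $\log w_n=\eps(\xi_0+\dots+\xi_n)$, we conclude that
\begin{equation}\label{GK}
\frac{\lambda''(0)}{\eps^2}=\sum_j\Cov_{\nu_0}(\xi_0,\xi_j).
\end{equation}

\emph{Step 2: the limit $\eps\to0$.} Let $\pi$ be a weak limit point of $\nu_0$ as $\eps\to0$. By Proposition~\ref{P3}, it is also the limit of $\nu_1$ along the same sequence. It is therefore shift invariant. By Theorem~\ref{T2}, it also satisfies $\pi(L\varphi)=0$ for polynomials $\varphi$, where $L$ is the generator of the limiting system
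\[
d\xi_j=\gamma^{j-1}\big[\ell_j(\xi)+s_j(b)\big]d\tau,\qquad db_j=-\kappa\gamma^jb_j\,d\tau+\gamma^{j/2}G(b_j)\,d\beta_j .
\]

Since $\Omega_0=1$, the equation for $b_0$ in \eqref{norm} is autonomous. Hence $\pi(b_0)=0$ and $\pi(b_0^2)=v$. The choice $\varphi=b_ib_j$ gives $\pi(b_ib_j)=0$ for $i\ne j$. The choice $\varphi=\xi_j$ and \eqref{coer} give $\pi(\xi_j)=0$. The choices $b_0\xi_j$ and $\xi_i\xi_j$ show that $Q_j=\pi(b_0\xi_j)$ and $P_{ij}=\pi(\xi_i\xi_j)$ solve \eqref{Q}--\eqref{P}.

To see that a bounded solution is unique, consider the difference of two solutions. Multiply the homogeneous form of \eqref{Q} by $W_jQ_j$ and sum. By \eqref{coer} with $\Omega_j=\gamma^j$, we get $Q=0$. Then multiply the homogeneous form of \eqref{P} by $W_iW_jP_{ij}$ and sum, which gives $P=0$ in the same way.

By dominated convergence, \eqref{GK} now tends to $\sum_jP_{0j}$. Apply the Cauchy--Schwarz inequality under $\pi$ to $\xi_1+\dots+\xi_n$ and $b_1+\dots+b_n$, and let $n\to\infty$. This yields
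\begin{equation}\label{CS}
v\sum_jP_{0j}\ge\Big(\sum_jQ_j\Big)^2 .
\end{equation}

\emph{Step 3: $\sum_jQ_j\ne0$.} Equation \eqref{Q} can be written as
\[
\kappa Q_j=\gamma^j\phi_j-\gamma^{j-1}\phi_{j-1},\qquad \phi_j=v(\mathbf e_{j-1}-\mathbf e_j)-2Q_j-Q_{j+1}.
\]
Let $q_n=\sum_{j\le n}Q_j$; the series converges by Step~1. Summing over $j\le n$ gives $\kappa q_n=\gamma^n\phi_n$, that is,
\begin{equation}\label{q}
(1+\kappa\gamma^{-n})q_n+q_{n+1}-2q_{n-1}=v(\mathbf e_{n-1}-\mathbf e_n).
\end{equation}

We construct a positive solution of the adjoint equation
\[
2\psi_{n+1}=(1+\kappa\gamma^{-n})\psi_n+\psi_{n-1}.
\]
The ratios $z_n=\psi_{n+1}/\psi_n$ must satisfy $2(z_n-1)=\kappa\gamma^{-n}-(1-1/z_{n-1})$. If $0\le z_{n-1}-1\le\kappa\gamma^{1-n}/2$, then
\[
\Big(1-\frac\gamma2\Big)\frac{\kappa\gamma^{-n}}2\le z_n-1\le\frac{\kappa\gamma^{-n}}2 .
\]
Start from $z_{-N}=1$ and let $N\to\infty$ along a diagonal subsequence. We obtain a sequence satisfying these bounds for all $n$. Since $\gamma<2$, the corresponding $\psi_n$ is positive and strictly increasing. It has a finite limit $\psi_\infty$, because $\sum_{n\ge0}(z_n-1)<\infty$.

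Multiply \eqref{q} by $\psi_n$. The left side becomes $J_n-J_{n-1}$, where $J_n=2\psi_{n+1}q_n+\psi_nq_{n+1}$. As $n\to-\infty$ we have $J_n\to0$. Summation over all $n$ gives
\[
3\psi_\infty\sum_jQ_j=v(\psi_1-\psi_0)>0 .
\]
By \eqref{CS}, $\chi_0>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
Take $p=is/\sqrt n$ and $\varphi=1$ in \eqref{main}. The characteristic function of $(\log w_n-n\lambda'(0))/\sqrt n$ then converges to $e^{-\lambda''(0)s^2/2}$, which gives the normal limit. Its variance is positive, so the probability that $k_n^hu_n$ lies in a given compact subset of $(0,\infty)$ tends to zero.

For the second statement, apply Markov's inequality and \eqref{Sp} at the orders $p\pm s$, with $s>0$ small. This gives
\begin{equation}\label{conc}
\E\big[u_n^p\,;\ |n^{-1}\log_2u_n+\zeta_p'|>\eta\big]\le C'e^{-c'n}\,S_p(k_n),
\end{equation}
with $c',C'>0$ independent of $n$. The complementary event therefore carries almost all of $S_p(k_n)$. On that event, $u_n^p$ lies between $k_n^{-ph-|p|\eta}$ and $k_n^{-ph+|p|\eta}$, and the assertion follows.
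\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
\emph{Convergence.} For a viscous state, \eqref{fl} and Lemma~\ref{L2} give, over unit intervals,
\[
\int\Pi_n\le C2^{n/3}\int w_n^2\le C2^{n/3}/d_n\to0\qquad(n\to\infty).
\]
By \eqref{bal}, the dissipation is therefore $\gamma(w_0\,dt-d\mathcal E)$ in the sense of distributions. By Lemma~\ref{L2}, the tails of the series for $\mathcal E$ are small in $L^1_{\rm loc}$, uniformly in $\Rey$. Theorem~\ref{T1} now gives convergence in law against every compactly supported $C^1$ function, and convergence of the mean rate.

The limit is $\gamma\Pi_\infty$, where $\Pi_\infty=w_0\,dt-d\mathcal E$ is computed in the inviscid state. There the tail of the energy satisfies
\[
\mathcal E_{>n}:=\frac12\sum_{j>n}\gamma^{-j}w_j^2\le C\gamma^{-n}w_n^2 .
\]
Hence $\mathcal E$ is continuous, and $\Pi_\infty=\Pi_n\,dt-d\mathcal E_{>n}$ for each $n$.

\emph{Dissipation over a few turnover times.} Call $J$ an $n$-interval if $\int_J\omega_n\,dt=L_0$. We take $L_0$ to be a large constant, and then $\eps_0$ so small that $\log w_n$ varies by at most $1$ on $J$. Since $\Pi_n/\omega_n\asymp\gamma^{-n}w_n^2$, for large $L_0$ the integral of $\Pi_n$ over $J$ is at least twice the absolute change of $\mathcal E_{>n}$. Thus, for any $t\in J$,
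\begin{equation}\label{loc}
\Pi_\infty(J)\asymp\int_Jw_n^3\,ds\asymp u_n(t)^2,\qquad |J|\asymp\frac1{k_nu_n(t)} .
\end{equation}
In particular, $\Pi_\infty$ charges every interval.

Let $J_n(t)$ be the $n$-interval that $t$ bisects with respect to the measure $\omega_n\,dt$. It extends a distance $\asymp1/\omega_n(t)$ on each side of $t$, and $1.5\le\omega_{n+1}/\omega_n\le2$. So these intervals can be used to compute the local dimension. By \eqref{loc}, if $-n^{-1}\log_2u_n(t)\to h$, then the local dimension at $t$ is $2h/(1-h)$.

\emph{The typical exponent.} Let $h=\zeta_3'$ and $\eta>0$. Let $\mathcal B_n$ be the set of $t\in[0,1]$ with $|n^{-1}\log_2u_n(t)+h|>2\eta$. Cover $[0,1]$ by consecutive $n$-intervals; they lie in a fixed bounded interval. For large $n$, the deviation exceeds $\eta$ throughout every such interval that meets $\mathcal B_n$. By \eqref{loc} and stationarity,
\[
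\E\,\Pi_\infty(\mathcal B_n)\le C\,\E\big[w_n^3\,;\ |n^{-1}\log_2u_n+h|>\eta\big].
\]
This is exponentially small by \eqref{conc} and $\zeta_3=1$. By the Borel--Cantelli lemma, almost surely, $-n^{-1}\log_2u_n(t)\to h$ for $\Pi_\infty$-almost every $t$.

Strict concavity, with $\zeta_0=0$ and $\zeta_3=1$, gives $h<1/3$. So the dimension is less than one. The bound on $\lambda'''$ gives $h=1/3-\chi/6+O(\eps^3)$, and hence the stated expansion.
\end{proof}

\section{Conclusion}

For a viscous, energy-conserving cascade, we have derived from the equations of motion the chain of statements proposed in~\cite{M}. The normalized measure has a scale-invariant double limit. This limit governs the structure functions through Perron--Frobenius eigenvalues, and the exponents are anomalous. The same argument yields Kolmogorov's lognormal law, the Parisi--Frisch formula and a fractal dissipation measure. Hidden symmetry holds here because the normalized dynamics forgets both ends of the inertial interval. Its invariant measure in $\X$ is unique, and so it must share the symmetry of the equations.

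The scope of the result is limited in two ways. First, the fluctuations must be bounded and weak, and the orders must satisfy $|p|\le c/\eps$. This excludes the white-noise model of~\cite{M26}. Second, the randomness is supplied by the coupling coefficients rather than generated by deterministic chaos. The conjecture is not proved here for the Sabra model or for the Navier--Stokes equations, where it remains open.

\end{document}
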